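\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\SP}{\mathrm{SP}^\infty}
\newcommand{\Free}{\mathcal{S}}
\newcommand{\Lot}{\otimes^{\mathrm{L}}}

\begin{document}

\title{Derived rings of finite amplitude and Quillen's conjecture in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A\to B$ be any map of commutative rings, or of simplicial commutative rings with finite amplitude. We prove that if its Andr\'e--Quillen homology with coefficients in a field of positive characteristic vanishes in all large degrees, then it vanishes in all degrees above two. This establishes Quillen's 1970 conjecture on the cotangent complex in positive and mixed characteristic. No noetherian or flat dimension hypothesis is needed, and in this generality the statement is false in characteristic zero. The proof rests on a multiplicative form of the principle that a derived ring with finite amplitude is a nilpotent thickening of its underlying ring. We also show that a finitely presented derived algebra over a field of positive characteristic has a stratified derived category exactly when it is quasi-smooth.
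\end{abstract}
\maketitle

\section{Introduction}
The singularities of a ring map $R\to S$ are measured by its cotangent complex $L_{S/R}$. For finite type maps of noetherian rings, small values of its projective dimension single out familiar classes. It is projective for smooth maps, and has dimension at most one for locally complete intersections. It has dimension at most two for quasi-complete intersections~\cite{AHS}, such as $k[t]/(t^2)\to k$. Quillen~\cite[Conjecture 5.6]{Quillen} predicted that the list ends there:
\begin{quote}
\emph{If $L_{S/R}$ has finite projective dimension, then this dimension is at most two.}
\end{quote}
He also conjectured that the bound improves to one when $S$ has finite flat dimension over $R$.

The second conjecture was proved by Avramov--Halperin~\cite{AH} in characteristic zero and by Avramov~\cite{Avramov} in general, and it was sharpened by Briggs--Iyengar~\cite{BI}. Without finite flat dimension, the cases of the first conjecture known to us are maps with one of the two rings locally a complete intersection~\cite{Avramov}, algebra retracts (Avramov--Iyengar~\cite{AI}), and a special case in characteristic $2$ (Turner~\cite{Turner05}).

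We approach the problem through derived rings, by which we mean simplicial commutative rings. Shaul--Williamson~\cite{SW} used the fact that a derived ring $A$ with finite amplitude is built from $\pi_0A$ to lift stratification and costratification from $\D(\pi_0A)$ to $\D(A)$. On modules, therefore, $A$ behaves like a nilpotent thickening of $\pi_0A$. They also found that proxy-smallness, which characterizes complete intersection maps by~\cite{BILP}, cannot be tested over $\pi_0A$. This leaves the problem of recognizing such maps in the derived setting. We prove a multiplicative form of their nilpotence principle, and show that it controls the cotangent complex.

Write $D_i(B/A;\ell)=\pi_i(L_{B/A}\Lot_B\ell)$ for Andr\'e--Quillen homology. The following is our main result; it is Theorem~\ref{thm:main} below.

\begin{thm*}
Let $A\to B$ be a map of derived rings with finite amplitude, for instance any map of commutative rings. Let $\pi_0B\to\ell$ be a map to a field of positive characteristic. If $D_i(B/A;\ell)=0$ for $i\gg0$, then $D_i(B/A;\ell)=0$ for all $i\geq3$.
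\end{thm*}

Derived rings are needed in the proof even when $A$ and $B$ are ordinary rings, since we apply the nilpotence principle to Koszul complexes. Specializing to noetherian rings gives the next statement, see Corollary~\ref{cor:quillen}. An effective version is given in Theorem~\ref{thm:effective}.

\begin{thm*}
Quillen's conjecture holds for every finite type map $R\to S$ of noetherian rings such that the residue fields of $S$ at its maximal ideals have positive characteristic.
\end{thm*}

This applies whenever $S$ has positive characteristic, is finitely generated over $\Z$, or is local of mixed characteristic. The positive characteristic part of Avramov's theorem is a formal consequence of the main theorem, now for arbitrary derived rings (Corollary~\ref{cor:lci}).

We do not settle Quillen's conjecture for noetherian $\mathbb{Q}$-algebras. In characteristic zero the main theorem fails both for non-noetherian rings and for noetherian derived rings (Example~\ref{ex:zero}), so that case requires an argument of a different kind.

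The proof compares two properties of the derived fibre $F$ of the map. We consider divided powers on the iterated loop rings of $F$. Finite amplitude of $A$ and $B$ makes these operations locally nilpotent as soon as one loops at least once (Theorem~\ref{thm:nilpotence}). On the other hand, if the Andr\'e--Quillen homology stops in degree $n\geq 2$, then they are not locally nilpotent after looping $n-2$ times (Theorem~\ref{thm:survival}). Hence $n\leq2$. The plan of opposing finiteness of Andr\'e--Quillen homology to nilpotence of operations is due to Turner, see Remark~\ref{rem:turner}.

The same classes obstruct stratification. This gives a converse to the stratification theorem of Shaul--Williamson, see Theorem~\ref{thm:strat} for a more general statement.

\begin{thm*}
Let $A$ be a finitely presented derived algebra over $\Z$ or over a field of positive characteristic. Then $\D(A)$ is stratified by $\pi_0A$ if and only if $A$ has finite amplitude, if and only if $A$ is quasi-smooth.
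\end{thm*}

\section{Preliminaries}
In this section we fix notation and construct the models that we use. For background on simplicial rings and the cotangent complex see~\cite{Illusie,Iyengar,SAG}. We use base change and the transitivity triangle for cotangent complexes freely.

All rings are commutative, and we grade homologically. For a derived ring $A$, let $N_iA=\bigcap_{j>0}\ker(d_j)\subseteq A_i$ be the normalized complex, with differential $d_0$ and homology $\pi_*A$. After reindexing it is a non-positive commutative DG-ring, and $\D(A)$ is its derived category. We say that $A$ has \emph{finite amplitude} if $\pi_iA=0$ for $i\gg0$.

For a ring $\Lambda$, let $\Lambda[n]$ be the reduced $\Lambda$-linearization of $\Delta^n/\partial\Delta^n$. Symmetric powers are formed degreewise. The next lemma follows from the d\'ecalage formulas, see~\cite[I.4.3.2.1]{Illusie} or~\cite[\S25.2.4]{SAG}.

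\begin{lem}\label{lem:sym}
Let $\Lambda$ be $\Z$ or a field.
\begin{enumerate}
\item The homotopy of $\Sym^m(\Lambda^e[1])$ is $\bigwedge^m\Lambda^e$, placed in degree $m$.
\item The homotopy of $\Sym^m(\Lambda[2])$ is $\Lambda$, placed in degree $2m$.
\item If $V$ is a degreewise free simplicial $\Lambda$-module with $\pi_0V=\pi_1V=0$, then $\pi_i\Sym^mV=0$ for $i<2m$.
\end{enumerate}
\end{lem}

For the rest of this section $k$ is a field. We call a derived $k$-algebra $F$ \emph{connected} if $\pi_0F=k$. We need the following case of the Hurewicz theorem~\cite[Proposition 25.3.6.1]{SAG}.

\begin{lem}\label{lem:hurewicz}
Let $P\to F$ be a map of connected derived $k$-algebras with cone $C$, and let $j\geq1$. Then $\pi_iC=0$ for all $i<j$ if and only if $D_i(F/P;k)=0$ for all $i<j$. In that case the natural map $\pi_jC\to D_j(F/P;k)$ is bijective.
\end{lem}

Let $P$ be a derived ring and let $a\in N_{j-1}P$ be a cycle, where $j\geq1$. To \emph{attach a $j$-cell along $a$} is to freely adjoin a $j$-simplex $x$ with $d_0x=a$ and $d_ix=0$ for $i>0$. In each simplicial degree the result is the polynomial extension on the degeneracies of $x$.

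\begin{defn}
A \emph{minimal cell algebra of dimension at most $n$} is the last term of a chain $k=P^0\subseteq\dots\subseteq P^n$ in which $P^j$ is obtained from $P^{j-1}$ by attaching a set of $j$-cells. We require the attaching cycles to lie in the square of the \emph{augmentation ideal}, that is, the ideal generated by the degeneracies of the cells. The algebra has \emph{dimension $n$} if there is at least one $n$-cell.
\end{defn}

If $P$ is a minimal cell algebra with augmentation ideal $J$, then $L_{P/k}\Lot_Pk\simeq J/J^2$, and the Hurewicz map is induced by $J\to J/J^2$. In particular the $i$-cells form a basis of $D_i(P/k;k)$.

\begin{lem}\label{lem:model}
Let $F$ be a connected derived $k$-algebra and let $n\geq0$. There is a map $P^n\to F$ from a minimal cell algebra of dimension at most $n$ which is bijective on $D_i(-/k;k)$ for $i\leq n$. If $D_i(F/k;k)=0$ for $n<i\leq M+1$, then $\pi_iP^n\to\pi_iF$ is bijective for $i\leq M$.
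\end{lem}
\begin{proof}
For any map $P^n\to F$ as in the first assertion, transitivity gives
\begin{equation}\label{eq:relative}
D_i(F/P^n;k)=0\ \text{ for } i\leq n,\qquad D_i(F/k;k)\xrightarrow{\ \cong\ }D_i(F/P^n;k)\ \text{ for } i>n.
\end{equation}
Thus the second assertion follows from the first and Lemma~\ref{lem:hurewicz}.

We start from $P^0=k$. Suppose that $P^{n-1}\to F$ has been constructed, with cone $C$, and let $J$ be the augmentation ideal of $P^{n-1}$. By~\eqref{eq:relative} and Lemma~\ref{lem:hurewicz},
\[\pi_nC\cong D_n(F/P^{n-1};k)\cong D_n(F/k;k),\]
and the connecting map $D_n(F/P^{n-1};k)\to D_{n-1}(P^{n-1}/k;k)$ is zero. By naturality of the Hurewicz map, the composite $\pi_nC\to\pi_{n-1}J\to\pi_{n-1}(J/J^2)$ is zero. So each element of $\pi_nC$ is represented by a pair $(a,b)$, where $a$ is a cycle in $J^2$, $b\in N_nF$, and $d_0b$ is the image of $a$.

Choose such pairs for a basis of $\pi_nC$. For each of them, attach a cell along $a$ and send it to $b$. The new cells map to a basis of $D_n(F/k;k)$, as required.
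\end{proof}

\begin{lem}\label{lem:line}
Let $P$ be a minimal cell algebra with finitely many cells, of which $e$ are $1$-cells, and let $J$ be its augmentation ideal. Then $\pi_i(J^M)=0$ for $i<2M-e$.
\end{lem}
\begin{proof}
By induction on dimension, give each cell and its degeneracies a positive weight which exceeds the weighted degree of its attaching cycle. Weighted degree defines an increasing, exhaustive filtration of $P$ by simplicial subspaces, which is bounded below. The associated graded ring has the same cells attached along zero. It is therefore $\Sym(k^e[1]\oplus V)$, where $V$ is a sum of copies of $k[j]$ with $j\geq2$.

Since $J^M$ is spanned by the monomials of length at least $M$, its associated graded is
\[\bigoplus_{a+b\geq M}\Sym^a(k^e[1])\otimes_k\Sym^bV.\]
By Lemma~\ref{lem:sym}, the summands with $a>e$ are acyclic. The others have no homotopy below degree $a+2b\geq2M-e$.
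\end{proof}

\section{Nilpotence of homotopy operations}
\subsection{Divided powers on loop rings}
By a \emph{nonunital ring} we mean a simplicial commutative ring which is not required to have a unit. Examples are derived rings and their simplicial ideals. For such a ring $J$, Cartan's divided powers on $\pi_*(\Z\oplus J)$ give natural functions
\[\gamma_N\colon\pi_{2m}J\to\pi_{2mN}J\qquad(m,N\geq1)\]
with $N!\,\gamma_N(z)=z^N$, see~\cite{Cartan,Richter}. The pointed mapping space $\Omega J=\mathrm{Map}_*(S^1,J)$ is a nonunital ring under pointwise operations, so the following makes sense.

\begin{defn}
For $r\geq0$ and $m\geq 1$, let $\gamma_N^{(r)}$ be the natural operation
\[\pi_{2m+r}J=\pi_{2m}\Omega^rJ\xrightarrow{\ \gamma_N\ }\pi_{2mN}\Omega^rJ=\pi_{2mN+r}J.\]
\end{defn}

The free nonunital ring on a pointed simplicial set $X$ is $\Free(X)=\bigoplus_{w\geq1}\Sym^w(\widetilde{\Z}X)$. Sending $x$ to $[x]-1$ identifies $\Z\oplus\Free(X)$, naturally in $X$, with the monoid ring of the infinite symmetric product $\SP X$. By the Dold--Thom theorem~\cite{DT}, it follows that $\pi_*(\Z\oplus\Free(S^n))$ is the Pontryagin ring $H_*(K(\Z,n);\Z)$. For $n=2$ this is the divided power ring $H_*(\mathbb{CP}^\infty;\Z)$. It is torsion-free, so $\gamma_N$ takes the fundamental class to the generator $b_N$ of degree $2N$.

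\begin{lem}\label{lem:ops}
Let $J$ be a nonunital ring and let $r\geq0$.
\begin{enumerate}
\item\label{item:boundary} If $0\to J'\to J\to J''\to0$ is an exact sequence of nonunital rings with connecting map $\partial$, then $\partial\gamma_N^{(r+1)}=\gamma_N^{(r)}\partial$.
\item\label{item:square} If $J^2=0$, then $\gamma_N^{(r)}=0$ for all $N\geq2$.
\item\label{item:weight} If $z\in\pi_{2+r}J$, then $\gamma_N^{(r)}z$ lies in the image of $\pi_{2N+r}(J^N)$.
\item\label{item:iterate} If $z\in\pi_{2+r}J$ and $p$ is prime, then $(\gamma_p^{(r)})^t\gamma_{p^s}^{(r)}z=u\,\gamma_{p^{s+t}}^{(r)}z$ for an integer $u$ prime to $p$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), the homotopy fibre $H=J\times_{J''}\mathrm{Map}_*(\Delta^1,J'')$ is a nonunital ring. There are ring maps $\Omega J''\to H\leftarrow J'$, the second of which is a weak equivalence. They induce $\partial$, and this fixes our sign convention. Now apply $\Omega^r$ and the naturality of $\gamma_N$.

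For the other parts, represent $z\in\pi_{2m}\Omega^rJ$ by a ring map $f\colon\Free(S^{2m})\to\Omega^rJ$. It sends the summand $\Sym^w$ into $\Omega^r(J^w)$. In (2), $f$ therefore factors through the quotient $\Z[2m]$, which has no homotopy in degree $2mN$. In (3) we have $m=1$, and $b_N$ lies in the summand $\Sym^N$ by Lemma~\ref{lem:sym}. Finally, (4) holds in $H_*(\mathbb{CP}^\infty;\Z)$, because
\[\gamma_p(b_{p^s})=\frac{(p^{s+1})!}{p!\,(p^s!)^p}\,b_{p^{s+1}}\]
and both numerator and denominator have $p$-adic valuation $(p^{s+1}-1)/(p-1)$.
\end{proof}

The next lemma is contained in Cartan's calculation of the homology of Eilenberg--MacLane spaces~\cite{Cartan}. We give a direct argument.

\begin{lem}\label{lem:free}
Let $k$ be a field of characteristic $p>0$ and let $n\geq2$. Let $\iota$ be the fundamental class of $G=\Sym(k[n])$, and put $\iota_s=\gamma_{p^s}^{(n-2)}\iota$ for $s\geq0$. Then each $\iota_s$ is non-zero, and so is every product of distinct $\iota_s$.
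\end{lem}
\begin{proof}
Put $r=n-2$. Since $\Sym$ preserves weak equivalences of simplicial vector spaces, we may use $S^2\wedge S^r$ as the model for $S^n$, where $S^r=(S^1)^{\wedge r}$. The ring map $\Free(S^2)\to\Omega^r\Free(S^n)$ representing the fundamental class is adjoint to the linearization of the natural map
\[\sigma\colon\SP(S^2)\wedge S^r\to\SP(S^n).\]
Hence $\iota_s=\sigma_*(\Sigma^rb_{p^s})$ in $\pi_*G=H_*(K(\Z,n);k)$.

The fundamental mod $p$ cohomology class of $K(\Z,n)$ pulls back along $\sigma$ to $\Sigma^rv$, where $v$ generates $H^2(\mathbb{CP}^\infty;\mathbb{F}_p)$. The Steenrod operation $\mathcal{P}^{p^{s-1}}\cdots\mathcal{P}^p\mathcal{P}^1$ commutes with suspension and sends $v$ to $v^{p^s}$; here $\mathcal{P}^i=\mathrm{Sq}^{2i}$ if $p=2$. Thus $\Sigma^rv^{p^s}$ lies in the image of $\sigma^*$. It pairs non-trivially with $\Sigma^rb_{p^s}$, so $\iota_s\neq0$.

Now let $s_1<\dots<s_t$. If $n=2$, then $\iota_{s_1}\cdots\iota_{s_t}$ is a multinomial coefficient times $b_{p^{s_1}+\dots+p^{s_t}}$, and this coeffic is prime to $p$ by Lucas' theorem. If $n\geq3$, the $\iota_s$ come from a suspension, so they are primitive in the Hopf algebra $H_*(K(\Z,n);k)$. Their degrees are distinct and positive. The $t$-fold coproduct of $\iota_{s_1}\cdots\iota_{s_t}$ therefore has $\iota_{s_1}\otimes\dots\otimes\iota_{s_t}\neq0$ as one of its multihomogeneous components.
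\end{proof}

\subsection{Finite amplitude implies nilpotence}
The proof that $\pi_0K$ builds a derived ring $K$ with finite amplitude uses the truncations of $K$, see~\cite[Lemma 1.6]{BILP} and~\cite[Proposition 4.2]{SW}. We need the same filtration together with its multiplication. This is a strict form of the familiar fact that Postnikov stages are square-zero extensions.

\begin{prop}\label{prop:chain}
Let $K$ be a derived ring with $\pi_iK=0$ for $i>c$. There is a finite chain of simplicial ideals of $K$ from $\ker(K\to\pi_0K)$ to $0$, in which $c$ of the successive quotients have zero multiplication and the others are acyclic.
\end{prop}
\begin{proof}
Let $Z_i$ and $Z_i'$ be the cycles and boundaries in $N_iK$. Both are ideals of $K_i$; for $Z_i'$ use the identity $a\cdot d_0b=d_0(s_0a\cdot b)$. For $W=Z_i$ or $Z_i'$, define a simplicial ideal of $K$ by
\[E(W)_q=\{a\in K_q\mid\theta^*a\in W\text{ for all }\theta\colon[i]\to[q]\}.\]
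Its normalized complex is $\cdots\to N_{i+2}K\to N_{i+1}K\to W\to0$. We obtain a chain
\[\ker(K\to\pi_0K)=E(Z_0')\supseteq E(Z_1)\supseteq E(Z_1')\supseteq\dots\supseteq E(Z_c)\supseteq E(Z_c')\supseteq0,\]
in which $E(Z_c')$ and the quotients $E(Z_{i-1}')/E(Z_i)$ are acyclic.

Let $i\geq1$ and $z,z'\in Z_i$. By the simplicial identities, $w=(s_0z-s_1z)\cdot s_0z'$ satisfies $d_0w=zz'$ and $d_jw=0$ for $j>0$. Hence $Z_i^2\subseteq Z_i'$, so $E(Z_i)/E(Z_i')$ has zero multiplication.
\end{proof}

\begin{thm}\label{thm:nilpotence}
Let $A\to B$ be a map of derived rings with finite amplitude, let $I\subseteq\pi_0A$ be an ideal, and put $F=(\pi_0A/I)\Lot_AB$. Let $p$ be prime and let $r,m\geq1$. For every $y\in\pi_{2m+r}F$ we have $(\gamma_p^{(r)})^ty=0$ for $t\gg0$. If $A$ and $B$ are ordinary rings and $I$ is generated by $d$ elements, then this holds for $t=d$.
\end{thm}
\begin{proof}
We may assume that $B$ is degreewise a polynomial ring over $A$. Then $-\otimes_AB$ is exact and preserves weak equivalences, and $F=(\pi_0A/I)\otimes_AB$. This is the filtered colimit of the corresponding rings for the finitely generated subideals of $I$, and $y$ comes from one of them. So we may assume that $I=(a_1,\dots,a_d)$.

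Let $K$ be obtained from $A$ by attaching $1$-cells along lifts of the $a_i$. In $\D(A)$ it is the Koszul complex on these elements. Therefore $\pi_0K=\pi_0A/I$, and there is an integer $c$ such that $K$ and $K\otimes_AB$ have no homotopy above degree $c$. For ordinary rings we can take $c=d$. With $E=\ker(K\to\pi_0K)$, there is an exact sequence
\[0\to E\otimes_AB\to K\otimes_AB\to F\to0.\]

Tensoring the chain of Proposition~\ref{prop:chain} with $B$ gives a chain of ideals of $E\otimes_AB$ with the same properties. Suppose that a homotopy class $z$ comes from one ideal of this chain, and consider the quotient by the next ideal. If the quotient is acyclic, then $z$ comes from the next ideal. If it has zero multiplication, then $\gamma_p^{(r-1)}z$ does, by Lemma~\ref{lem:ops}(\ref{item:square}). It follows that $(\gamma_p^{(r-1)})^c$ is zero on $\pi_{2m+r-1}(E\otimes_AB)$.

By Lemma~\ref{lem:ops}(\ref{item:boundary}), for $t\geq c$ we have
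\[\partial(\gamma_p^{(r)})^ty=(\gamma_p^{(r-1)})^t\partial y=0.\]
So $(\gamma_p^{(r)})^ty$ lifts to $\pi_{2mp^t+r}(K\otimes_AB)$, which is zero since $2mp^t+r>c$.
\end{proof}

\begin{rem}
The hypothesis $r\geq1$ is essential. For $A=k[t]/(t^2)$, $I=(t)$ and $B=k$, the ring $\pi_*F=\mathrm{Tor}^A(k,k)$ contains a free divided power algebra on a class of degree two. This is the source of the number two in Quillen's conjecture.
\end{rem}

\subsection{A top cell obstructs nilpotence}
A cell of top dimension need not define a homotopy class. We now show that its high divided powers do.

\begin{thm}\label{thm:survival}
Let $k$ be a field of characteristic $p>0$, and let $P$ be a minimal cell algebra over $k$ of dimension $n\geq2$. There is a map of derived $k$-algebras $q\colon P\to G=\Sym(k[n])$ such that $\iota_s$ lies in the image of $\pi_*q$ for all $s\gg0$. If $P$ has only $e<\infty$ cells of dimension one, then this holds whenever $2p^s>n+e-3$.
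\end{thm}
\begin{proof}
Choose an $n$-cell $x$, with attaching cycle $a$. Every attaching cycle of $P$ lies in the augmentation ideal of $P^{n-1}$. So there is a surjection $q\colon P\to G$ which sends $x$ to the generator and all other cells to zero. Let $W$ be its kernel. Up to sign, $\partial\iota\in\pi_{n-1}W$ is the class of $a$.

Take the cells occurring in $a$, those occurring in their attaching cycles, and so on. They generate a minimal cell algebra $P'\subseteq P^{n-1}$ with finitely many cells, of which $e'$, say, are $1$-cells. Its augmentation ideal $J$ is contained in $W$, and $a\in J^2$. Thus $\partial\iota$ is the image of a class $\alpha\in\pi_{n-1}(J^2)$.

If $n=2$, then $P'=\Sym(k^{e'}[1])$, so $\pi_1(J^2)=0$ by Lemma~\ref{lem:sym}. Hence $\iota$ lifts to $\pi_2P$, and by naturality so do all the $\iota_s$.

Let $n\geq3$ and $N=p^s$. By Lemma~\ref{lem:ops}(\ref{item:boundary}), $\partial\iota_s$ is the image of $\gamma_N^{(n-3)}\alpha$. By Lemma~\ref{lem:ops}(\ref{item:weight}), applied to the nonunital ring $J^2$, this class comes from $\pi_{2N+n-3}(J^{2N})$. By Lemma~\ref{lem:line} that group is zero when $2N+n-3<4N-e'$. So $\partial\iota_s=0$ whenever $2p^s>n+e'-3$, and then $\iota_s$ lifts to $\pi_*P$.
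\end{proof}

\begin{rem}\label{rem:turner}
Turner~\cite{Turner00,Turner02} studied simplicial algebras with bounded Andr\'e--Quillen homology by analogy with Serre's theorem on the homotopy groups of finite complexes. In~\cite{Turner05} he showed in characteristic $2$ that nilpotence of certain homotopy operations bounds the degree of this homology, and he deduced a special case of Quillen's conjecture. Theorem~\ref{thm:survival} is a version of his criterion which holds at all primes and without finite type hypotheses. Theorem~\ref{thm:nilpotence} supplies the required nilpotence for all rings. The operations themselves are classical and go back to Cartan~\cite{Cartan}.
\end{rem}

\section{Quillen's conjecture}
\subsection{The vanishing theorem}
We now combine the two halves of the previous section.

\begin{thm}\label{thm:main}
Let $A\to B$ be a map of derived rings with finite amplitude, and let $\pi_0B\to\ell$ be a map to a field of characteristic $p>0$. If $D_i(B/A;\ell)=0$ for $i\gg0$, then $D_i(B/A;\ell)=0$ for all $i\geq3$.
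\end{thm}
\begin{proof}
Adjoining a set of polynomial variables of degree zero to $A$ preserves finite amplitude. By transitivity it does not change $D_i(B/A;\ell)$ for $i\geq2$. So we may assume that $\pi_0A\to\pi_0B$ is surjective. After localizing at the kernel of $\pi_0A\to\ell$, we may also assume that $\pi_0A$ and $\pi_0B$ are local, with common residue field $k\subseteq\ell$. Then $F=k\Lot_AB$ is a connected derived $k$-algebra, and by base change
\[D_i(B/A;\ell)\cong D_i(F/k;k)\otimes_k\ell.\]

Suppose that the last non-zero group $D_n(F/k;k)$ has $n\geq3$, and put $r=n-2\geq1$. By Lemma~\ref{lem:model} there is a weak equivalence $P\to F$ from a minimal cell algebra of dimension $n$. Theorem~\ref{thm:survival} gives a map $q\colon P\to G$, an integer $s$, and a class $y\in\pi_{2p^s+r}P$ with $q_*y=\iota_s$. By Lemmas~\ref{lem:ops}(\ref{item:iterate}) and~\ref{lem:free}, for every $t$ there is an integer $u$ prime to $p$ with
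\[q_*(\gamma_p^{(r)})^ty=u\,\iota_{s+t}\neq0.\]
But $(\gamma_p^{(r)})^ty=0$ for $t\gg0$ by Theorem~\ref{thm:nilpotence}, which is a contradiction.
\end{proof}

\begin{cor}\label{cor:lci}
Let $A\to B$ be any map of derived rings, and let $\pi_0B\to\ell$ be a map to a field of positive characteristic such that $\ell\Lot_AB$ has finite amplitude. If $D_i(B/A;\ell)=0$ for $i\gg0$, then $D_i(B/A;\ell)=0$ for all $i\geq2$.
\end{cor}
\begin{proof}
Put $F=\ell\Lot_AB$. Base change and transitivity for $\ell\to F\to\ell$ give
\[D_i(B/A;\ell)\cong D_i(F/\ell;\ell)\cong D_{i+1}(\ell/F;\ell).\]
Now apply Theorem~\ref{thm:main} to $F\to\ell$.
\end{proof}

For noetherian rings, Corollary~\ref{cor:lci} is the positive characteristic case of Avramov's theorem~\cite{Avramov}. Turner~\cite{Turner00,Turner02} proved versions for simplicial algebras under noetherian hypotheses.

\subsection{Noetherian rings}
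We next deduce the conjecture in its original form.

\begin{cor}\label{cor:quillen}
Let $R$ be a noetherian ring and let $S$ be an $R$-algebra essentially of finite type. Assume that $S/\mathfrak{n}$ has positive characteristic for every maximal ideal $\mathfrak{n}$. If $L_{S/R}$ has finite flat dimension, then it has projective dimension at most two.
\end{cor}
\begin{proof}
The complex $L_{S/R}$ is connective with finitely generated homology modules~\cite{Quillen,Iyengar}. Its projective dimension is therefore the supremum of those $i$ such that $D_i(S/R;S/\mathfrak{n})\neq0$ for some maximal ideal $\mathfrak{n}$. The result follows from Theorem~\ref{thm:main}.
\end{proof}

The proof of Theorem~\ref{thm:main} only uses vanishing in a finite range of degrees, which can be made explicit.

\begin{thm}\label{thm:effective}
Let $R$ be a noetherian local ring of embedding dimension $d$, whose residue field $k$ has characteristic $p>0$. Let $S$ be the quotient of $R$ by a proper ideal which is minimally generated by $e$ elements. If $D_n(S/R;k)\neq0$ for some $n\geq3$, then $D_j(S/R;k)\neq0$ for some $j$ with
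\[n<j<n+p^{d+1}(n+e).\]
\end{thm}
\begin{proof}
Put $F=k\Lot_RS$ and take $P^n\to F$ as in Lemma~\ref{lem:model}. The algebra $P^n$ has dimension $n$, and its number of $1$-cells is $\dim_kD_1(S/R;k)=e\geq1$. Let $s\geq0$ be minimal with $2p^s>n+e-3$, so that $2p^s\leq p(n+e-3)$. By Theorem~\ref{thm:survival}, $\iota_s$ lifts to some $y\in\pi_*P^n$.

The class $(\gamma_p^{(n-2)})^dy$ has degree $M=2p^{s+d}+n-2$. It is non-zero because it maps to a unit multiple of $\iota_{s+d}$, and it maps to zero in $\pi_MF$ by Theorem~\ref{thm:nilpotence}. By Lemma~\ref{lem:model}, we have $D_j(F/k;k)\neq0$ for some $n<j\leq M+1$. Finally, $M+1<n+p^{d+1}(n+e)$.
\end{proof}

The following examples show that Theorem~\ref{thm:main} is sharp.

\begin{ex}
The map $k[t]/(t^2)\to k$ has Andr\'e--Quillen homology exactly in degrees one and two, so the bound cannot be lowered. The maps $k\to\Sym(k[3])$ and $\Sym(k[2])\to k$ both have Andr\'e--Quillen homology exactly in degree three. Hence finite amplitude is needed for both rings.
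\end{ex}

\begin{ex}\label{ex:zero}
Let $k$ have characteristic zero. Then $\pi_*\Sym(k[3])$ is an exterior algebra on one class of degree three. So $k\to\Sym(k[3])$ is a map of noetherian derived rings with finite amplitude whose Andr\'e--Quillen homology lies exactly in degree three.

The same happens for ordinary rings. Let $R=k[x,y,z]$ and $\mathfrak{m}=(x,y,z)$, and let $S$ be the trivial extension of $R$ by the local cohomology module $H^3_\mathfrak{m}(R)$. As $k\Lot_RH^3_\mathfrak{m}(R)\simeq k[3]$, the homotopy of $k\Lot_RS$ consists of one copy of $k$ in each of the degrees zero and three. A generator in degree three defines a weak equivalence $\Sym(k[3])\to k\Lot_RS$. Therefore $D_i(S/R;k)\neq0$ if and only if $i=3$.
\end{ex}

\section{Stratification of finitely presented derived rings}
In this section we return to derived categories. Let $A$ be a derived ring with $\pi_0A$ noetherian. An object of $\D(A)$ \emph{builds} the objects of the localizing subcategory which it generates. The category $\D(A)$ is \emph{stratified} by $\pi_0A$ if support classifies its localizing subcategories by subsets of $\mathrm{Spec}\,\pi_0A$. It is \emph{costratified} if cosupport classifies its colocalizing subcategories in the same way, see~\cite{BIK11,BIK12}.

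Shaul--Williamson proved that each of these two properties holds if and only if $\pi_0A$ builds $A$~\cite[Corollaries 3.16, 3.17 and Theorem 4.11]{SW}, and that finite amplitude is sufficient. We show that it is also necessary in the following situation.

A derived algebra $A$ over a noetherian ring $R$ is \emph{finitely presented} if $\pi_0A$ is a finitely generated $R$-algebra and $L_{A/R}$ is perfect. It is \emph{quasi-smooth} if, in addition, $D_i(A/R;k)=0$ for all $i\geq2$ and all residue fields $k$ at maximal ideals of $\pi_0A$. Equivalently, $A$ is locally a Koszul complex over a smooth $R$-algebra~\cite[\S2.3]{KR}.

\begin{thm}\label{thm:strat}
Let $A$ be a finitely presented derived algebra over a regular noetherian ring $R$. Assume that the residue fields of $\pi_0A$ at its maximal ideals have positive characteristic. Then the following are equivalent:
\begin{enumerate}
\item $\D(A)$ is stratified by $\pi_0A$;
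\item $\D(A)$ is costratified by $\pi_0A$;
\item $\pi_0A$ builds $A$;
\item the functor $\pi_0A\Lot_A-$ is conservative on $\D(A)$;
\item $A$ is quasi-smooth over $R$;
\item $A$ has finite amplitude.
\end{enumerate}
\end{thm}
\begin{proof}
We recalled above that (1), (2) and (3) are equivalent and follow from (6). The implication (3)$\Rightarrow$(4) is~\cite[Proposition 2.7]{SW}, and (5)$\Rightarrow$(6) holds because Koszul complexes have finite amplitude.

Suppose that (5) fails. Then there is a residue field $k$ at a maximal ideal such that the last non-zero group $D_n(A/R;k)$ has $n\geq2$. Replacing $R$ by a polynomial ring in finitely many variables, we may assume that $R\to\pi_0A$ is surjective. Then $F=k\Lot_RA$ is connected, and it is equivalent to a minimal cell algebra of dimension $n$.

By Theorem~\ref{thm:survival} and Lemma~\ref{lem:free}, there are classes $y_1,y_2,\ldots\in\pi_{>0}F$ such that $y_1\cdots y_t\neq0$ for all $t$. Following Bass~\cite{Bass}, form the telescope
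\[X=\mathrm{hocolim}\bigl(F\xrightarrow{y_1}\Sigma^{-|y_1|}F\xrightarrow{y_2}\Sigma^{-|y_1|-|y_2|}F\to\cdots\bigr)\]
in $\D(F)$. The unit of $F$ survives in $\pi_0X$, so $X\not\simeq0$. On the other hand, each $y_i$ maps to zero in $k$, so $k\Lot_FX\simeq0$.

Since $R$ is regular, the $F$-module $\pi_0A\Lot_AF\simeq k\Lot_R\pi_0A$ has finite amplitude. It is therefore built from $k=\pi_0F$ in $\D(F)$ by~\cite[Proposition 4.2]{SW}. Hence
\[\pi_0A\Lot_AX\simeq(\pi_0A\Lot_AF)\Lot_FX\simeq0,\]
and (4) fails.
\end{proof}

\begin{rem}
The hypothesis on the characteristic is again necessary. The derived ring $\Sym(\mathbb{Q}[3])$ is finitely presented over $\mathbb{Q}$ and has finite amplitude, so its derived category is stratified, but it is not quasi-smooth.
\end{rem}

\end{document}
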